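# Finite-time blow-up without symmetry or finite variance for NLS in the full intercritical range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonlinear Schrödinger equation with competing inhomogeneous nonlinearities. We prove that every $H^1$ solution below the ground-state action with negative virial functional blows up in finite time, in every dimension and for all intercritical powers. No symmetry or decay is assumed. The theorem includes the single-power inhomogeneous equation, and also the classical focusing NLS for all $0<s_c<1$, where the result was known only for $s_c\le 1/2$. The proof uses a virial weight that is built scale by scale and selected by minimization.

## 1. Introduction

Let $N\ge1$ and $\kappa\in\{0,1\}$, and consider
$$i\partial_tu+\Delta u=\kappa|x|^{-b_1}|u|^{p_1-2}u-|x|^{-b_2}|u|^{p_2-2}u,\qquad u(0)=u_0\in H^1(\mathbb R^N).\tag{1}$$
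Put $A_j=\frac N2(p_j-2)+b_j$. We assume throughout that
$$0\le b_j<\min\{2,N\},\quad 2<p_j<\frac{2(N-b_j)}{(N-2)_+},\quad A_2>\max\{2,A_1\},\quad b_1=0\text{ if }b_2=0.\tag{H}$$
When $\kappa=0$, we set $b_1=0$ and fix any $p_1\in(2,p_2)$.

For $w\in H^1$, let $e_1=\frac\kappa{p_1}|x|^{-b_1}|w|^{p_1}$ and $e_2=\frac1{p_2}|x|^{-b_2}|w|^{p_2}$. Define
$$M=\|w\|_2^2,\qquad G=\|\nabla w\|_2^2,\qquad P_j=\int e_j,$$
$$E=\tfrac12G+P_1-P_2,\qquad K=G+A_1P_1-A_2P_2.$$
For $\omega\ge0$, the action and the ground-state level are
$$S_\omega=E+\tfrac\omega2M,\qquad m_\omega=\inf\{S_\omega(w):w\in H^1\setminus\{0\},\ K(w)=0\}.$$

Equation (1) has a unique maximal solution $u\in C((-T_-,T_+);H^1)$. It conserves $M$ and $E$, and $\|\nabla u(t)\|_2\to\infty$ at a finite endpoint; see [3, Chapter 4] and [7, Proposition 1.1]. The question is whether the condition
$$S_\omega(u_0)<m_\omega,\qquad K(u_0)<0\tag{2}$$
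forces blow-up in finite time.

### Previous results

**Competing nonlinearities** ($\kappa=1$, $b_j>0$, $2<A_1<A_2$). Gou, Majdoub and Saanouni [7, Theorem 1.5] proved finite-time blow-up under (2) in three cases:

- $|x|u_0\in L^2$;
- $u_0$ is radial and $\max\{p_1,p_2\}\le6$;
- $\max\{p_1,p_2\}\le2+4/N$.

**One inhomogeneous power** ($\kappa=0$, $b_2>0$). Bai and Li [1] treated general data for $p_2\le2+4/N$; see also Cardoso and Farah [2]. For larger powers, [1] gives only the alternative between finite-time blow-up and unbounded growth in infinite time.

**The classical equation** ($\kappa=0$, $b_2=0$). The finite-variance and radial arguments go back to Glassey [6] and Ogawa–Tsutsumi [11]. For general data, the blow-up or grow-up alternative was proved in [9, 4]. Holmer and Roudenko [9] conjectured finite-time blow-up for the 3D cubic equation, and Yang [13] recently proved it. Liu and Yang [10] extended this to $N\ge2$ and $p_2\le2+4/(N-1)$, that is, to $0<s_c\le1/2$. They show in [10, Remark 3.3] that their key estimate fails for $s_c>1/2$.

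### New results

**Theorem 1.** Assume (H), and let $u$ be the maximal solution with nonzero data $u_0\in H^1$.

**(a)** If (2) holds for some $\omega\ge0$, then $u$ blows up in finite time in both directions. Moreover, $T_-+T_+$ is bounded in terms of $M(u_0)$, $E(u_0)$, $\omega$ and the parameters of (1).

**(b)** Without assuming (2), every $[t_1,t_2]\subset(-T_-,T_+)$ of length $T$ satisfies
$$\int_{t_1}^{t_2}(t-t_1)(t_2-t)\|\nabla u(t)\|_2^2\,dt\le C(T+T^3),$$
where $C$ depends only on $M(u_0)$, $E(u_0)$ and the parameters of (1).

Part (a) removes all three extra hypotheses from [7, Theorem 1.5]. (For $\omega=0$, the level in [7] is an infimum over a larger space, so it is at most our $m_0$.) It applies to all data of negative energy.

Part (b) holds at every energy. If $T_+=\infty$, it gives $\sup_{t\ge0}\int_t^{t+1}\|\nabla u\|_2^2<\infty$, so no global solution has $\|\nabla u(t)\|_2\to\infty$. If $T_+<\infty$, it gives $\int_0^{T_+}(T_+-t)\|\nabla u\|_2^2\,dt<\infty$.

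**Corollary 2.** Consider $i\partial_tu+\Delta u+|x|^{-b}|u|^{p-2}u=0$ with $N\ge1$, $0\le b<\min\{2,N\}$ and $s_c=\frac N2-\frac{2-b}{p-2}\in(0,1)$. Let $Q$ be the ground state and $\varsigma=(1-s_c)/s_c$. If $u_0\in H^1$ satisfies
$$E(u_0)M(u_0)^\varsigma<E(Q)M(Q)^\varsigma,\qquad G(u_0)M(u_0)^\varsigma>G(Q)M(Q)^\varsigma,$$
then $u$ blows up in finite time in both directions.

This covers the range $1/2<s_c<1$ left open in [10], and the range $p>2+4/N$ left open in [1]. We make no claim about the mass-critical or energy-critical endpoints.

### Method

As in [13, 10], the virial weight depends on the mass distribution. We choose it to minimize $\int\phi|u(t)|^2$, possibly with a penalty, over a fixed bounded family. The second time derivative of the minimum is then bounded above by the virial identity for a frozen weight.

For the classical equation, the nonlinearity matters only at points where $\int_{B(x,\lambda)}|u|^2\gtrsim\lambda^{d}$ for some $\lambda$, with $d=N-4/(p-2)$. When $d>1$, the one-dimensional marginals used in [13, 10] need not detect these points. We construct weights that satisfy, up to small errors, $\nabla^2\phi\le1$ everywhere and $\Delta\phi\ge N-1$ at these points. Losing one direction is affordable, because $(N-1)(p-2)>4$ exactly when $d>1$. This construction, in Section 4, is the main new ingredient.

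Inequalities between a symmetric matrix and a number refer to its eigenvalues. We write $\mathcal M$ for the uncentered Hardy–Littlewood maximal operator.

## 2. Adapted weights

Call a real function $\Theta\in C^2\cap W^{2,\infty}(\mathbb R^N)$ *admissible* if $\nabla\Delta\Theta\in L^2_{\rm loc}$ and $\|f\nabla\Delta\Theta\|_2\le C_\Theta\|f\|_{H^1}$ for all $f\in H^1$.

Let $\Theta$ be admissible. If $b_2>0$, assume also that $\nabla\Theta$ is a constant multiple of $x$ near $0$. Then $V(t)=\int\Theta|u(t)|^2$ is $C^2$, and
$$\tfrac14V''=\int\nabla^2\Theta(\nabla u,\nabla\bar u)+\tfrac14\int\nabla\Delta\Theta\cdot\nabla|u|^2+\int\Gamma_1e_1-\int\Gamma_2e_2,\tag{3}$$
where
$$\Gamma_j=\frac{p_j-2}{2}\Delta\Theta+b_j\frac{x\cdot\nabla\Theta}{|x|^2}.$$

For smooth weights with bounded derivatives, this is the standard localized virial identity [7, Lemma 5.3]. In general, mollify $\Theta$ radially and pass to the limit in the time-integrated identity. The constant $C_\Theta$ does not increase under mollification, so by density $f\nabla\Delta\Theta_\varepsilon\to f\nabla\Delta\Theta$ in $L^2$ for every $f\in H^1$. The other terms converge by dominated convergence. Finally, the right side of (3) is continuous in $t$.

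Let $2+4/N<p<2N/(N-2)_+$, and put
$$d=N-\frac4{p-2}\in(0,\min\{2,N\}),\qquad \nu=\begin{cases}N,&d\le1,\\N-1,&d>1.\end{cases}$$
In both cases $\nu(p-2)>4$. Let $\mathcal X_\Lambda=\{v\in H^1:\|v\|_2\le1,\ \|\nabla v\|_2\le\Lambda\}$.

**Proposition 3.** Let $\gamma\in\{\nu,N\}$ and $0<\delta<1$. There is $C_*=C_*(N,p,\delta)$ with the following property. For every $\Lambda>0$, one can assign to each $v\in\mathcal X_\Lambda$ an admissible weight $\phi_v$ and a number $c_v$ such that:

- **(W1)** $\int\phi_v|v|^2+c_v\le\int\phi_w|v|^2+c_w$ for all $w\in\mathcal X_\Lambda$.
- **(W2)** $|c_v|+\|\phi_v\|_\infty+\|\nabla\phi_v\|_\infty\le C_*$.
- **(W3)** $-\delta\le\nabla^2\phi_v\le1+\delta$ and $\Delta\phi_v\le\gamma+\delta$.
- **(W4)** $\|v\nabla\Delta\phi_v\|_2\le\delta\|\nabla v\|_2$.
- **(W5)** $\int_{\{\Delta\phi_v<\nu-\delta\}}|v|^p\le\delta\|\nabla v\|_2^2$.
- **(W6)** $\Delta\phi_v(x)\ge\gamma-\delta$ whenever $\int_{B(x,1)}|v|^2\ge\delta$.

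It is essential that $C_*$ does not depend on $\Lambda$.

We first observe that, for a small $\theta=\theta(N,p,\delta)\in(0,\delta]$, property (W5) follows from:

- **(W5′)** If $\int_{B(x,\lambda)}|v|^2\ge\theta\lambda^d$ for some $\lambda>0$, then $\Delta\phi_v(x)\ge\nu-\delta$.

This is Hedberg's argument [8]. Let $x$ be a Lebesgue point of $v$ with $v(x)\ne0$ and $\Delta\phi_v(x)<\nu-\delta$. Summing Poincaré's inequality over dyadic balls shows that $v(x)$ differs from the mean of $v$ on $B(x,\lambda)$ by at most $C\lambda\,\mathcal M|\nabla v|(x)$. By (W5′), for every $\lambda>0$,
$$|v(x)|\le C\lambda\,\mathcal M|\nabla v|(x)+C\theta^{1/2}\lambda^{-2/(p-2)}.$$
Choose $\lambda$ so that the last term equals $|v(x)|/2$. This gives
$$|v(x)|^p\le C\theta^{(p-2)/2}\big(\mathcal M|\nabla v|(x)\big)^2,$$
and (W5) follows from the $L^2$ bound for $\mathcal M$.

Proposition 3 is proved in Section 4 for $d>1$, and in Section 5 for $d\le1$.

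## 3. Proof of Theorem 1 from Proposition 3

### 3.1. A variational bound

Put $\alpha=\frac12-\frac1{A_2}>0$ and $\alpha_1=1-\frac{A_1}{A_2}>0$. Then
$$E-K/A_2=\alpha G+\alpha_1P_1.$$
In particular $m_\omega\ge0$, and $E(u_0)<0$ implies (2) with $\omega=0$.

Suppose $K(w)<0$, and let $w_\lambda=\lambda^{N/2}w(\lambda\,\cdot)$. Then
$$K(w_\lambda)=\lambda^2G+A_1\lambda^{A_1}P_1-A_2\lambda^{A_2}P_2$$
vanishes at some $\lambda\in(0,1)$. Since $G(w_\lambda)$ and $P_1(w_\lambda)$ are nondecreasing in $\lambda$,
$$K(w)<0\quad\Longrightarrow\quad\alpha G(w)+\alpha_1P_1(w)+\tfrac\omega2M(w)\ge m_\omega.\tag{4}$$

Under (2), put $\beta=m_\omega-S_\omega(u_0)>0$. By the conservation laws $K(u(t))$ never vanishes, so it stays negative. Then (4) gives
$$K(u(t))\le-A_2\beta.\tag{5}$$

### 3.2. A bounded substitute for the variance

Below, $M$ and $E$ are the mass and energy of $u$, and $Y=G+P_1$. Note that $P_2\le Y+|E|$. The constants $C,c>0$ depend only on $M$, $E$ and the equation.

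**Lemma 4.** There are $C_1,c_1>0$, with the dependence stated in Theorem 1, for which the following holds. On every $[t_1,t_2]\subset(-T_-,T_+)$ there is a continuous function $\Phi$ with $|\Phi|\le C_1$. For each $t_0\in(t_1,t_2)$ there is a $C^2$ function $V\ge\Phi$ with $V(t_0)=\Phi(t_0)$ and
$$V''(t_0)\le C_1-c_1G(u(t_0)).$$
Under (2), one also has $V''(t_0)\le-c_1$.

**Proof when $b_1=b_2=0$.** Here $p_1<p_2$ and $p_2>2+4/N$. Apply Proposition 3 with $p=p_2$, $\gamma=N$ and a small $\delta$. Put $v=M^{-1/2}u$, and take $\Lambda$ so that $v([t_1,t_2])\subset\mathcal X_\Lambda$. Define
$$\Phi(t)=\int\phi_{v(t)}|u(t)|^2+Mc_{v(t)},\qquad V(t)=\int\phi_{v(t_0)}|u(t)|^2+Mc_{v(t_0)}.$$
By (W1) and (W2), $\Phi$ is the minimum of a uniformly bounded, equicontinuous family of functions that contains $V$. It remains to estimate $V''(t_0)$. All quantities below are evaluated at $t_0$.

Let $\mu=\nu(p_2-2)/2>2$. From (3) and (W3)–(W5),
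$$\tfrac14V''\le G+A_1P_1-\mu P_2+C\delta(1+Y).$$
Fix $\mu'\in(2,\mu)$. Since $2<p_1<p_2$, we have $A_1P_1\le(\mu-\mu')P_2+C$. Also,
$$G-\mu'P_2=\mu'E-(\tfrac{\mu'}2-1)G-\mu'P_1.$$
Thus, for all sufficiently small $\delta$,
$$\tfrac14V''\le C-cY.\tag{6}$$
This proves the first bound. It also gives $V''\le-1$ when $Y\ge Y_0$, with $Y_0$ independent of $\delta$.

Now assume (2) and $Y\le Y_0$. With $Z'=\{\Delta\phi_v<N-\delta\}$, identity (3) gives
$$\tfrac14V''\le K(u)+C\delta+C\int_{Z'}|v|^{p_2}.$$
Tile $\mathbb R^N$ by cubes $\mathcal Q$ of diameter $1/2$. If $\mathcal Q$ meets $Z'$, then $\|v\|_{L^2(\mathcal Q)}^2<\delta$ by (W6). Interpolating with the $H^1$ bound gives $\|v\|_{L^{p_2}(\mathcal Q)}^{p_2-2}\le C\delta^c$. By Sobolev's inequality on $\mathcal Q$,
$$\int_{\mathcal Q}|v|^{p_2}\le C\delta^c\|v\|_{H^1(\mathcal Q)}^2.$$
Summing over these cubes and using (5), we get $\frac14V''\le-\beta$ for small $\delta$.

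**Proof when $b_2>0$.** Fix a smooth nondecreasing $\zeta_0$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For large $R$, put $\zeta(x)=\zeta_0(\log|x|/\log R)$. Then $\zeta=0$ on $B(0,R)$, and
$$|\nabla^j\zeta|\le\frac{C}{|x|^j\log R}\qquad(1\le j\le3).$$
Let $v=M^{-1/2}\zeta u$. We distinguish two cases.

*Case I: $p_2>2+4/N$ and $p_1<p_2$.* Apply Proposition 3 with $p=p_2$ and $\gamma=\nu$. Put $\mu=\nu(p_2-2)/2$ and $\mu_1=\nu(p_1-2)/2$.

*Case II: $p_2\le2+4/N$ or $p_1\ge p_2$.* Put $\phi_v=0$, $c_v=0$, $\mu=A_2$ and $\mu_1=0$.

In both cases $\mu>\max\{2,\mu_1\}$. We choose first $\delta$, then $R$, and finally $\Lambda$ with $v([t_1,t_2])\subset\mathcal X_\Lambda$. Only $\Lambda$ depends on the time interval.

Let $\Theta_0$ be the compactly supported radial function with $\nabla\Theta_0=\frac\mu{A_2}(1-\zeta^2)x$. Put
$$\Phi(t)=\int(\Theta_0+\zeta^2\phi_{v(t)})|u(t)|^2+Mc_{v(t)}.$$
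Define $V$ by freezing $\phi=\phi_{v(t_0)}$ and $c_{v(t_0)}$ in this formula. As before, $\Phi$ is continuous, it is bounded independently of $\Lambda$, and $V$ touches it from above at $t_0$.

By (W2) and (W3), the weight $\Theta=\Theta_0+\zeta^2\phi$ satisfies
$$\nabla^2\Theta=\frac\mu{A_2}(1-\zeta^2)\,\mathrm{Id}+\zeta^2\nabla^2\phi+o(1),$$
$$\frac{x\cdot\nabla\Theta}{|x|^2}=\frac\mu{A_2}(1-\zeta^2)+o(1),\qquad \nabla\Delta\Theta=\zeta^2\nabla\Delta\phi+o(1).$$
Here $o(1)\to0$ as $R\to\infty$, uniformly in $x$, $t_0$ and $\Lambda$. For large $R$, (W4) bounds the second term of (3) by $C\delta(1+Y)$, and (W3) gives
$$\Gamma_1\le\frac{\mu A_1}{A_2}(1-\zeta^2)+\mu_1\zeta^2+C\delta,\qquad \Gamma_2\ge\mu-C\delta-C\zeta^2\mathbf 1_Z.$$
Here $Z=\{\Delta\phi<\nu-\delta\}$ in Case I, and $Z=\mathbb R^N$ in Case II.

We claim that $\int_Z\zeta^2e_2\le C\delta(1+Y)$ for large $R$.

- In Case I, use $\zeta^2\le\delta+\delta^{-p_2/2}\zeta^{p_2}$ and (W5). The integral is at most $\delta P_2+C\delta^{-p_2/2}R^{-b_2}(1+G)$.
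- If $p_2\le2+4/N$, the Gagliardo–Nirenberg inequality bounds it by $CR^{-b_2}(1+G)$.
- If $p_1\ge p_2$, then $\kappa=1$, and $A_1<A_2$ forces $b_1<b_2$. Since $|u|^{p_2}\le|u|^{p_1}+|u|^2$, the integral is at most $CR^{b_1-b_2}P_1+CR^{-b_2}$.

Insert these bounds and $P_2=\frac12G+P_1-E$ in (3):
$$\begin{aligned}\tfrac14V''\le{}&\mu E-\mu\int(1-\zeta^2)\big(\alpha|\nabla u|^2+\alpha_1e_1\big)\\&-\int\zeta^2\Big[(\tfrac\mu2-1)|\nabla u|^2+(\mu-\mu_1)e_1\Big]+C\delta(1+Y).\end{aligned}\tag{7}$$
For small $\delta$, this implies (6). So again $V''\le-1$ when $Y\ge Y_0$, with $Y_0$ independent of $\delta$ and $R$.

Finally, assume (2) and $Y\le Y_0$. Let $w=\varphi(\cdot/R)u$, where $\varphi\in C_c^\infty(B(0,1))$, $0\le\varphi\le1$, and $\varphi=1$ on $B(0,1/2)$. Since $\|u\|_{H^1}\le C$ and $b_2>0$,
$$G(w)\le\int_{|x|<R}|\nabla u|^2+o(1),\qquad P_1(w)\le\int_{|x|<R}e_1,\qquad P_2(w)\ge P_2(u)-o(1).$$
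By (5), $K(w)<0$ for large $R$. Hence (4) gives
$$\int_{|x|<R}\big(\alpha|\nabla u|^2+\alpha_1e_1\big)\ge m_\omega-\tfrac\omega2M-o(1)=E+\beta-o(1).$$
Now (7) yields $\frac14V''\le-\mu\beta+C\delta+o(1)\le-\beta$, for small $\delta$ and then large $R$. ∎

### 3.3. Conclusion

Let $F(t)=c_1G(u(t))-C_1$ for part (b), and $F(t)=c_1$ for part (a). For $\varepsilon>0$, solve $W''=F-\varepsilon$ with $W(t_1)=W(t_2)=0$.

If $\Phi+W$ had an interior minimum at $t_0$, so would $V+W$. This is impossible, since $(V+W)''(t_0)\le-\varepsilon$. Hence $\Phi+W\ge-C_1$, and so $-W\le2C_1$. Integrating by parts,
$$\int_{t_1}^{t_2}(t-t_1)(t_2-t)(F-\varepsilon)\,dt=-2\int_{t_1}^{t_2}W\,dt\le4C_1T.$$
Let $\varepsilon\to0$. The first choice of $F$ gives (b). The second gives $T^2\le24C_1/c_1$, which proves (a). ∎

**Proof of Corollary 2.** We have $K(Q)=0$, and the sharp Gagliardo–Nirenberg inequality [12, 5] reads
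$$A_2P_2(w)\le G(w)\left(\frac{G(w)M(w)^\varsigma}{G(Q)M(Q)^\varsigma}\right)^{A_2/2-1}.$$
If $w\ne0$ and $K(w)=0$, then $E(w)=\alpha G(w)$, and therefore $E(w)M(w)^\varsigma\ge E(Q)M(Q)^\varsigma$. So $(M(w),E(w))$ lies on or above the decreasing convex curve $E=E(Q)M(Q)^\varsigma M^{-\varsigma}$.

The point $(M(u_0),E(u_0))$ lies strictly below this curve. If $-\omega/2$ is the slope of the tangent at $M(u_0)$, it follows that $S_\omega(u_0)<m_\omega$. The two hypotheses also give $K(u_0)=A_2\big(E(u_0)-\alpha G(u_0)\big)<0$. Apply Theorem 1(a). ∎

## 4. Proposition 3 for $1<d<2$

Here $N\ge2$ and $\nu=N-1$. Fix $\chi\in C_c^\infty((-1,1)^N)$ with $\chi\ge0$ and $\sum_{z\in\mathbb Z^N}\chi(x-z)=1$. In particular, $\int\chi=1$. In Sections 4.1–4.5, $C$ depends only on $N$.

### 4.1. Building blocks

The next lemma provides a finite family of functions in dimension $k\le2$. Wherever a member has small Laplacian, it can be lowered by $r^2$ on a ball of radius $r$, at a cost of about $r^{k+2}$ elsewhere. The proof cuts a convex function by an affine one, a device familiar from Monge–Ampère theory.

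**Lemma 5.** There is $c_0=c_0(N)\in(0,1)$ with the following property. For $k\in\{1,2\}$ and $0<r\le\varepsilon\le c_0$, there is a finite set $\mathcal B^k\subset C^\infty(\mathbb R^k)$, containing $0$, whose elements $\psi$ satisfy:

- **(B1)** $|\psi|+|\nabla\psi|\le C\varepsilon$, $\ -\varepsilon\le\nabla^2\psi\le1$, and $|\nabla^3\psi|\le C/r$.
- **(B2)** If $\psi\ne0$, then $\int_{\mathbb R^N}\chi(x)\psi(\Pi x)\,dx\ge r^4$ for every $k\times N$ matrix $\Pi$ with orthonormal rows.
- **(B3)** If $|y|\le N$ and $\Delta\psi(y)\le c_0$, there is $\tilde\psi\in\mathcal B^k$ with
$$\tilde\psi\le\psi-r^2\mathbf 1_{B(y,r)}+C\varepsilon^{-4}r^{k+2}\quad\text{on }B(0,N).$$

**Proof.** *Step 1: an infinite family.* Let $g_0(x)=|x|^2/(2\varepsilon)$. Let $\mathcal G$ be the set of convex $g:\mathbb R^k\to\mathbb R$ with $g\ge g_0$ and $g-g_0\in L^1$. The Moreau envelope
$$\hat g(x)=\min_{x'}\big(g(x')+\tfrac12|x-x'|^2\big)$$
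is convex, and so is $|x|^2/2-\hat g$. Thus $\hat g\in C^{1,1}$ and $0\le\nabla^2\hat g\le1$. Also $\hat g_0=|x|^2/(2+2\varepsilon)$, with the minimum attained at $x'=\varepsilon x/(1+\varepsilon)$.

Define
$$f_g=\hat g-\hat g_0,\qquad a_g=\varepsilon^{-2k}\int(g-g_0),\qquad\Psi_g=a_g-f_g.$$
Then $\Psi_{g_0}=0$ and $-\varepsilon\le\nabla^2\Psi_g\le1$. Since $0\le f_g(x)\le(g-g_0)\big(\varepsilon x/(1+\varepsilon)\big)$,
$$\int f_g\le4\varepsilon^ka_g.\tag{8}$$
Because $f_g\ge0$ and $\nabla^2f_g\le1$, we have $|\nabla f_g|^2\le2f_g$. So $\sqrt{f_g}$ is $1$-Lipschitz, which gives $\|f_g\|_\infty^{1+k/2}\le C\int f_g$.

Let $\mathcal G_0=\{g\in\mathcal G:a_g\le\|f_g\|_\infty\}$; it contains $g_0$. For $g\in\mathcal G_0$, the preceding bounds give $\|f_g\|_\infty\le C\varepsilon^2$, and hence $|\Psi_g|+|\nabla\Psi_g|\le C\varepsilon$. For $g\notin\mathcal G_0$, we have $\Psi_g\ge0=\Psi_{g_0}$. Therefore
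$$\text{for every }g\in\mathcal G\text{ there is }g'\in\mathcal G_0\text{ with }\Psi_{g'}\le\Psi_g.\tag{9}$$

*Step 2: the finite family.* Fix a smooth radial probability density $\vartheta$ on $\mathbb R^k$ that is positive exactly on $B(0,1)$. Fix $C_0\ge4$ with $C_0^2\int_{B(0,1/4)}\vartheta\ge8$. Put $s=C_0r$ and $\vartheta_s=s^{-k}\vartheta(\cdot/s)$.

By Arzelà–Ascoli, the set $\{\Psi_g*\vartheta_s:g\in\mathcal G_0\}$ contains a finite $r^4$-net for the supremum norm on $B(0,N)$. Let $\mathcal B^k$ consist of $0$ and the elements of this net, each increased by the constant $r^4$.

Property (B1) follows from Step 1. Property (B2) holds because, by (8),
$$\int\chi(x)(\Psi_g*\vartheta_s)(\Pi x)\,dx\ge a_g-C\int f_g\ge0$$
when $c_0$ is small.

*Step 3: lowering a block.* There is an absolute $c'>0$ such that, for $W\in C^{1,1}(\mathbb R^k)$,
$$0\le\nabla^2W\le1,\quad W(0)=0,\quad\nabla W(0)=0,\quad\int\vartheta\,\Delta W\le c'\quad\Longrightarrow\quad W\le\tfrac18\text{ on }\overline{B(0,1)}.\tag{10}$$
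Otherwise, a subsequence of counterexamples with $c'\to0$ converges locally uniformly. The limit is convex, satisfies $0\le W\le|x|^2/2$, and is harmonic in $B(0,1)$. It is therefore affine there, hence zero, which is a contradiction. We require $3c_0\le c'$.

Let $\psi$ and $y$ be as in (B3). For some $g\in\mathcal G_0$, the difference $\psi-\Psi_g*\vartheta_s$ is the constant $0$ or $r^4$. The function $W=|x|^2/2-\hat g$ then satisfies $(\Delta W*\vartheta_s)(y)\le c_0+2\varepsilon\le c'$. Let $l_0$ be the tangent affine function of $\hat g$ at $y$. Rescaling (10) gives
$$\tfrac12|x-y|^2-\tfrac18s^2\le\hat g(x)-l_0(x)\le\tfrac12|x-y|^2\qquad(|x-y|\le s).$$
Put $l=l_0+s^2/4$ and $D=(l-\hat g)_+$. Then $D\le s^2/4$, and $D\ge s^2/8$ on $B(y,s/2)$. Since $\hat g>l$ on $\partial B(y,s)$, convexity shows that $D$ is supported in $B(y,s)$.

Let $h=\nabla l$ and $\tilde g=\max\{g,\ l+|h|^2/2\}$. The Moreau envelope of $l+|h|^2/2$ is $l$, so $f_{\tilde g}\ge f_g+D$. On the other hand, $\hat g(x+h)\le g(x)+|h|^2/2$, so
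$$l(x)+\tfrac12|h|^2-g(x)\le(l-\hat g)(x+h).$$
Thus $\int(\tilde g-g)\le\int D\le Cr^{k+2}$. It follows that $\tilde g\in\mathcal G$ and
$$\Psi_{\tilde g}\le\Psi_g-D+C\varepsilon^{-4}r^{k+2}.$$
By the choice of $C_0$, we have $D*\vartheta_s\ge r^2$ on $B(y,r)$. Apply (9) to $\tilde g$, convolve with $\vartheta_s$, and pass to the corresponding element of $\mathcal B^k$. This last step costs at most $2r^4\le2r^{k+2}$, so (B3) follows. ∎

### 4.2. The family of weights

Put
$$\sigma=\frac{2-d}6,\qquad r_i=i^{-1/20},\qquad\varepsilon_i=r_i^\sigma,\qquad\eta_i=i^{-1+\sigma/40}.$$
These sequences decrease to $0$, and
$$\sum_i\big(\eta_i\varepsilon_i+\eta_i^3+\eta_i^2r_i^{-10}\big)<\infty,\qquad i\eta_i\to\infty.\tag{11}$$
Fix a large $i_0=i_0(N,d,\delta)$, and let $n\ge i_0$ be arbitrary. Define scales by
$$\ell_{i_0}=1,\qquad\ell_{i+1}=\frac{r_i\ell_i}{3N}.$$
Let $\mathcal B_i^k$ be the set given by Lemma 5 for $(r_i,\varepsilon_i)$.

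A *site* is a pair $(i,z)$ with $i_0\le i\le n$ and $z\in\ell_i\mathbb Z^N$. A *labelling* assigns to each site a pair $(\psi^1,\psi^2)\in\mathcal B_i^1\times\mathcal B_i^2$. Given a labelling, we define smooth functions $\phi_i$ recursively, with $\phi_i=0$ for $i<i_0$.

At the site $(i,z)$, put
$$H_{i,z}=\nabla^2\phi_{i-3}(z).$$
The delay of three generations will be used in Section 4.4. Call the site *open* if $\operatorname{tr}H_{i,z}<\gamma$ and $H_{i,z}$ has an eigenvalue less than $1$.

At an open site, let $k=2$ if there are at least two eigenvalues less than $1$, counted with multiplicity, and let $k=1$ otherwise. Let the rows of the $k\times N$ matrix $\Pi$ be orthonormal eigenvectors with such eigenvalues, chosen by a fixed rule from $H_{i,z}$. With $\psi=\psi^k$ taken from the label, put
$$\xi_{i,z}(x)=\chi(x)\psi(\Pi x).$$
At all other sites put $\xi_{i,z}=0$. Then set
$$\phi_i=\phi_{i-1}+T_i,\qquad T_i(x)=\eta_i\ell_i^2\sum_z\xi_{i,z}\Big(\frac{x-z}{\ell_i}\Big).$$
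Let $\mathcal F_n$ be the set of functions $\phi=\phi_n$ obtained from all labellings.

### 4.3. Bounds for every labelling

By (B1),
$$|T_i|\le C\eta_i\ell_i^2,\quad|\nabla T_i|\le C\eta_i\ell_i,\quad|\nabla^2T_i|\le C\eta_i,\quad|\nabla^3T_i|\le\frac{C\eta_i}{r_i\ell_i}.\tag{12}$$
So every $\phi\in\mathcal F_n$ is admissible, and $|\phi|+|\nabla\phi|\le C$ independently of $n$.

The sequence $\eta_i/(r_i\ell_i)$ at least doubles at each step, so $|\nabla^3\phi_{i-3}|\le C\eta_i/\ell_i$. Together with (12), this gives
$$|\nabla^2\phi_i(x)-H_{i,z}|\le C\eta_i\qquad\text{if }|x-z|\le N\ell_i.\tag{13}$$
Write $x_z=(x-z)/\ell_i$. The product rule and (B1) give
$$\nabla^2T_i(x)=\eta_i\sum_{(i,z)\text{ open}}\chi(x_z)\,\Pi^{\mathsf T}\nabla^2\psi(\Pi x_z)\,\Pi+O(\eta_i\varepsilon_i),\tag{14}$$
where $\Pi$ and $\psi$ depend on the site. We now verify (W3).

*Lower bound.* By (14), $\nabla^2T_i\ge-C\eta_i\varepsilon_i$. By (11), for large $i_0$,
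$$\nabla^2(\phi_i-\phi_j)\ge-\frac\delta{4N}\qquad(j\le i\le n).\tag{15}$$
In particular, $\nabla^2\phi_i\ge-\delta/(4N)$.

*Trace.* If some open site $(i,z)$ has $|x-z|\le N\ell_i$, then (13) gives $\Delta\phi_i(x)\le\gamma+C\eta_i$. Otherwise $\Delta\phi_i(x)=\Delta\phi_{i-1}(x)$. By induction, $\Delta\phi\le\gamma+\delta$.

*Upper bound.* Fix $x$. Let $a_i$ be the largest eigenvalue of $\nabla^2\phi_i(x)$, with unit eigenvector $e$, and suppose $a_i\ge1+\delta/2$. At each site contributing to (14), we have $|(a_i-H_{i,z})e|\le C\eta_i$ by (13). The rows of $\Pi$ are eigenvectors of $H_{i,z}$ with eigenvalues less than $1$, so $|\Pi e|\le C\eta_i/\delta$. Testing (14) against $e$ shows that, in all cases,
$$a_i\le\max\big\{1+\tfrac\delta2,\ a_{i-1}+C\delta^{-2}\eta_i^3+C\eta_i\varepsilon_i\big\}.$$
By (11), $a_n\le1+\delta$ for large $i_0$. Thus (W3) holds throughout $\mathcal F_n$.

### 4.4. Minimizers and their third derivatives

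Let $v\in H^1$ with $\|v\|_2\le1$. The labellings form a product of finite sets, which is compact. On each bounded set, $\phi$ depends on only finitely many labels, and $|\phi|\le C$. Hence $\int\phi|v|^2$ is a continuous function of the labelling and attains its minimum. Fix a minimizing labelling.

Let $(i,z)$ be an open site with data $k,\Pi,\psi$. Put $\tilde v(x)=\ell_i^{N/2}v(z+\ell_ix)$ and $B=B(0,2N)$. We claim that
$$\int\chi(x)(\psi-\tilde\psi)(\Pi x)|\tilde v(x)|^2\,dx\le Cr_i^6\int_B|\tilde v|^2\qquad\text{for all }\tilde\psi\in\mathcal B_i^k.\tag{16}$$

To prove this, replace $\psi$ by $\tilde\psi$ in this one label. One summand of $T_i$ changes, while $T_{i+1}$ and $T_{i+2}$ do not. A later summand, at a site $(j,z')$, can change only if $\nabla^2\phi_{j-3}(z')$ changes, and it is supported in $B(z',N\ell_j)$. By induction, all changes lie within distance $N\sum_{j\ge i}\ell_j<2N\ell_i$ of $z$. By (12), the later changes have total size at most
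$$C\sum_{j\ge i+3}\eta_j\ell_j^2\le C\eta_i\ell_i^2r_i^6.$$
Minimality, after division by $\eta_i\ell_i^2$, gives (16).

Suppose now that $\psi\ne0$. Let $a$ be the mean of $\tilde v$ on $B$, and put $X=\|\tilde v\|_{L^2(B)}$ and $X'=\|\tilde v-a\|_{L^2(B)}\le X$. For large $i_0$ we have $|\xi_{i,z}|\le1$. Then (B2) and (16), with $\tilde\psi=0$, give
$$Cr_i^6X^2\ge\int\xi_{i,z}|\tilde v|^2\ge r_i^4|a|^2-2XX'=\frac{r_i^4}{|B|}(X^2-X'^2)-2XX'.$$
Hence $X\le Cr_i^{-4}X'$ for large $i_0$.

Let $\Omega_i$ be the union of the balls $B(z,2N\ell_i)$ over the open sites of generation $i$ with $\psi\ne0$. These balls have bounded overlap, so Poincaré's inequality yields
$$\int_{\Omega_i}|v|^2\le Cr_i^{-8}\ell_i^2\|\nabla v\|_2^2.$$
The function $T_i$ is supported in $\Omega_i$, and the third-derivative bounds in (12) grow geometrically. Therefore
$$|\nabla^3\phi|^2\le C\sum_i\frac{\eta_i^2}{r_i^2\ell_i^2}\mathbf 1_{\Omega_i}.$$
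By (11), for large $i_0$,
$$\|v\nabla\Delta\phi\|_2^2\le C\sum_{i\ge i_0}\eta_i^2r_i^{-10}\,\|\nabla v\|_2^2\le\delta^2\|\nabla v\|_2^2.$$
This is (W4).

### 4.5. Minimizers detect concentration

Put $\gamma_1=\gamma$ and $\gamma_2=N-1$. Thus $\gamma_q\le\min\{\gamma,N+1-q\}$ for $q\in\{1,2\}$.

**Lemma 6.** There is $J_0\ge i_0$, independent of $n$ and $v$, with the following property. If $q\in\{1,2\}$, $\ell_n\le\lambda\le\ell_{J_0}$, and
$$\int_{B(x,\lambda)}|v|^2\ge\lambda^{q-6\sigma},$$
then the minimizer satisfies $\Delta\phi(x)\ge\gamma_q-\delta$.

**Proof.** Suppose that $\Delta\phi(x)<\gamma_q-\delta$. Choose $J\in[J_0,n]$ with $\ell_{J+1}<\lambda\le\ell_J$, and put
$$\rho_i=\int_{B(x,3N\ell_i)}|v|^2>0\qquad(i_0\le i\le J).$$
Call $i\in[i_0,J-1]$ *good* if $\rho_{i+1}\ge r_i^{q-5\sigma}\rho_i$. Let $J'$ be the number of good indices.

*A positive proportion of the indices is good.* The sequence $\rho_i$ is nonincreasing and at most $1$, so
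$$\ell_{J+1}^{\,q-6\sigma}\le\rho_J\le\prod_{i\text{ not good}}r_i^{\,q-5\sigma}.$$
As $J\to\infty$, both $\log(1/\ell_{J+1})$ and $\sum_{i_0\le i<J}\log(1/r_i)$ equal $(\frac1{20}+o(1))J\log J$. Each good index removes at most $\frac1{20}\log J$ from the latter sum. Taking logarithms,
$$(q-5\sigma)(J-J')\le(q-6\sigma+o(1))J.$$
The $o(1)$ is independent of $n$, $v$ and $x$. So $J'\ge\sigma J/3$ if $J_0$ is large.

*Each good index increases the Laplacian.* Let $i$ be good. Choose $z\in\ell_i\mathbb Z^N$ with $\chi(x_z)\ge2^{-N}$. By (15) and (13), for large $i_0$,
$$\operatorname{tr}H_{i,z}\le\Delta\phi(x)+\tfrac\delta4+C\eta_i<\gamma_q-\tfrac\delta2.$$
Also $H_{i,z}\ge-\delta/(4N)$. If fewer than $q$ eigenvalues were less than $1$, the trace would be at least $N+1-q-\delta/4$, which is impossible. So the site is open, and $k\ge q$.

We claim that $\Delta\psi(\Pi x_z)>c_0$. If not, take $\tilde\psi$ from (B3) with $y=\Pi x_z$. For large $i_0$, we have $\chi\ge2^{-N-1}$ on $B(x_z,r_i)$. The matrix $\Pi$ maps this ball into $B(y,r_i)$. Moreover, by the definition of $\ell_{i+1}$,
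$$\int_{B(x_z,r_i)}|\tilde v|^2=\rho_{i+1},\qquad\int_B|\tilde v|^2\le\rho_i.$$
Thus (16) gives
$$2^{-N-1}r_i^2\rho_{i+1}\le C\big(r_i^{\,q+2-4\sigma}+r_i^6\big)\rho_i.$$
Hence $\rho_{i+1}\le Cr_i^{\,q-4\sigma}\rho_i$. This contradicts goodness once $Cr_{i_0}^\sigma<1$, and proves the claim.

By (14), each good $i$ therefore satisfies
$$\Delta T_i(x)\ge2^{-N}c_0\eta_i-C\eta_i\varepsilon_i.$$
Every other $i\le n$ satisfies $\Delta T_i(x)\ge-C\eta_i\varepsilon_i$. Summing,
$$\Delta\phi(x)\ge2^{-N}c_0\,\frac\sigma3\,J\eta_J-C\sum_{i\ge i_0}\eta_i\varepsilon_i.$$
By (11), the right side exceeds $N$ if $J_0$ is large. This contradicts $\Delta\phi(x)<\gamma_q-\delta$. ∎

### 4.6. Rescaling

Choose $L\ge1$, depending only on $N,p,\delta$, such that
$$L\ell_{J_0}\ge\theta^{-1/d},\qquad L^{1-d}\le\delta.$$
Fix $d'\in(d,2)$. For $v\in\mathcal X_\Lambda$, the Hölder and Sobolev inequalities give
$$\int_{B(x,\lambda)}|v|^2\le C_{N,d'}(1+\Lambda^2)\lambda^{d'}.$$
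So the hypothesis of (W5′) forces $\lambda_*\le\lambda\le\theta^{-1/d}$, for some $\lambda_*\in(0,1]$ that depends on $\Lambda$ but not on $v$ or $x$. Choose $n$ with $L\ell_n\le\lambda_*$.

For $v\in\mathcal X_\Lambda$, let $\phi\in\mathcal F_n$ be a minimizer for $v_L=L^{N/2}v(L\,\cdot)$. Define
$$\phi_v(x)=L^2\phi(x/L),\qquad c_v=0.$$
Then (W1) holds by minimality, and (W2) holds with $C_*=CL^2$. Properties (W3) and (W4) are invariant under this scaling.

Under the hypothesis of (W5′), we have $\ell_n\le\lambda/L\le\ell_{J_0}$ and
$$\int_{B(x/L,\lambda/L)}|v_L|^2\ge\theta\lambda^d\ge(\lambda/L)^d.$$
Since $d=2-6\sigma$, Lemma 6 with $q=2$ gives (W5′).

Under the hypothesis of (W6), we have $\ell_n\le1/L\le\ell_{J_0}$ and
$$\int_{B(x/L,1/L)}|v_L|^2\ge\delta\ge(1/L)^{1-6\sigma}.$$
Lemma 6 with $q=1$ gives (W6). ∎

## 5. Proposition 3 for $0<d\le1$

Here $\gamma=\nu=N$. We use a periodic version of the slope-constrained projection and logarithmic averaging of Yang [13] and Liu–Yang [10]. The one-dimensional ideas are theirs. Periodization makes the weight itself bounded, which Section 3 requires.

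Put $h_1=\theta^{1/d}/8$, $h_0=e^{-n}h_1$ and $L=1/(\delta h_0)$, where $n=n(\delta)$ is large. Let $\mathbb T=\mathbb R/L\mathbb Z$. Consider $\rho=f^2$ with $0\le f\in H^1(\mathbb T)$ and $\int_{\mathbb T}\rho\le1$. Its mean $\bar\rho$ is at most $\delta h_0$.

**A maximal function.** For $s\in\mathbb R$, define
$$U_s(x)=2\int_0^1(1-\tau)\rho(x+\tau s)\,d\tau,\qquad\rho^*=\sup_sU_s\ge\rho.$$
By the mean value theorem, there is $y$ between $x$ and $x+s$ with
$$f(y)^2=\int_0^1\rho(x+\tau s)\,d\tau\le2U_{2s}(x)\le2\rho^*(x).\tag{17}$$
For $s\ne0$, integration by parts gives $U_s'(x)=\frac2s\big(f(y)^2-f(x)^2\big)$. Hence $|U_s'|\le5\sqrt{\rho^*}\,\mathcal Mf'$. This bound is independent of $s$ and lies in $L^2(\mathbb T)$. Therefore $\rho^*\in H^1(\mathbb T)$ and
$$|(\rho^*)'|\le5\sqrt{\rho^*}\,\mathcal Mf'.\tag{18}$$

**A minimization problem.** For $h\in[h_0,h_1]$, choose $g$ on $\mathbb R$ with $g''=h+\bar\rho-\rho$. Then $g$ is the sum of $hx^2/2$, an affine function and a periodic function. Let $g^{**}$ be its convex envelope, and put $D=g-g^{**}\ge0$.

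The function $D$ is periodic, because $g(\cdot+L)-g$ is affine. The envelope is tangent to $g$ on $\{D=0\}$ and affine on each complementary interval. So $D\in C^{1,1}$, with $D''=g''$ on $\{D>0\}$ and $D''=0$ a.e. on $\{D=0\}$. Also, $D(x)=0$ exactly when the tangent at $x$ lies below $g$. By Taylor's formula, this means $\rho^*(x)\le h+\bar\rho$.

Let $\varphi_h$ be the periodic function of mean zero with $h\varphi_h''=\rho-\bar\rho+D''$. Then, almost everywhere,
$$\varphi_h''=\begin{cases}1,&\rho^*-\bar\rho>h,\\(\rho-\bar\rho)/h,&\rho^*-\bar\rho\le h.\end{cases}\tag{19}$$
In particular, $-\delta\le\varphi_h''\le1$, $|\varphi_h'|\le L$ and $|\varphi_h|\le L^2$.

The function $\varphi_h$ minimizes
$$\mathcal J_h(\varphi)=\int_{\mathbb T}\varphi\rho+\frac h2\int_{\mathbb T}(\varphi')^2$$
among all $\varphi\in W^{2,\infty}(\mathbb T)$ of mean zero with $\varphi''\le1$. Indeed,
$$\mathcal J_h(\varphi)-\mathcal J_h(\varphi_h)\ge\int_{\mathbb T}(\varphi-\varphi_h)(\rho-h\varphi_h'')=\int_{\mathbb T}D\,(1-\varphi'')\ge0.$$

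**Averaging.** Let $\varphi[\rho]$ and $c[\rho]$ be the averages of $\varphi_h$ and $\frac h2\int(\varphi_h')^2$ with respect to the probability measure $dh/(nh)$ on $[h_0,h_1]$. Put
$$H=\min\big\{h_1,\max\{h_0,\rho^*-\bar\rho\}\big\}.$$
By (19),
$$n\,\varphi[\rho]''=\log(H/h_0)+(\rho-\bar\rho)(H^{-1}-h_1^{-1}).$$
Thus $\varphi[\rho]\in H^3(\mathbb T)$, and $\varphi[\rho]''=1$ wherever $\rho^*\ge2h_1$.

The third derivative vanishes a.e. on $\{H=h_1\}$. Elsewhere we have $\rho\le\rho^*\le2H$ and $\bar\rho\le H$, so $n|\varphi[\rho]'''|\le C(|H'|+|\rho'|)/H$. With (18), this gives
$$f\,|\varphi[\rho]'''|\le\frac Cn\,\mathcal Mf'\quad\text{a.e.},\tag{20}$$
with an absolute constant $C$.

**The weight.** For $v\in\mathcal X_\Lambda$ and $1\le j\le N$, define the periodized marginal
$$\rho_j(s)=\sum_{m\in\mathbb Z}\int_{\{x_j=s+mL\}}|v|^2.$$
When $N=1$, the integral means evaluation at the point. The reverse triangle inequality, applied to difference quotients, gives $\|(\sqrt{\rho_j})'\|_{L^2(\mathbb T)}\le\|\partial_jv\|_2$. Put
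$$\phi_v(x)=\sum_{j=1}^N\varphi[\rho_j](x_j),\qquad c_v=\sum_{j=1}^Nc[\rho_j].$$

The periodized marginals of any $w\in H^1$ are bounded by $C_L\|w\|_{H^1}^2$, so $\phi_v$ is admissible. Property (W1) follows by averaging the minimality of $\varphi_h$, since the class of competitors does not depend on $\rho$. Properties (W2) and (W3) follow from the bounds after (19). Property (W4) follows, for large $n$, from (20) and the maximal inequality on $L^2(\mathbb T)$, whose constant does not depend on $L$.

Finally, suppose $\int_{B(x,\lambda)}|v|^2\ge\theta\lambda^d$. Then $\lambda\le\theta^{-1/d}$. For each $j$, the mean of $\rho_j$ over one of the intervals $(x_j-\lambda,x_j)$ and $(x_j,x_j+\lambda)$ is at least
$$\tfrac12\theta\lambda^{d-1}\ge\tfrac12\theta^{1/d}=4h_1.$$
By (17), $\rho_j^*(x_j)\ge2h_1$. Hence $\Delta\phi_v(x)=N$. This proves (W5′), and also (W6) because $\theta\le\delta$.

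The proofs of Proposition 3 and Theorem 1 are complete. ∎
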